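\documentclass{amsart}
\usepackage{amssymb}
\title{Rigidity of complex, hypercomplex and HKT nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}{Lemma}[section]
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\GC}{G_{\mathbb C}}
\newcommand{\gc}{{\mathfrak g}_{\mathbb C}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\wX}{\widetilde X}

\begin{document}

\begin{abstract}
We prove that every deformation in the large of a complex nilmanifold is a
complex nilmanifold. We deduce that a compact hypercomplex manifold is a
hypercomplex nilmanifold as soon as one of its complex structures is
deformation equivalent to a complex nilmanifold. Such a manifold carries an HKT
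metric if and only if its hypercomplex structure is abelian. There is no
restriction on the dimension or on the nilpotency step. The proofs rest on a
characterization of complex nilmanifolds by the number of holomorphic functions
on the universal covering on which the fundamental group acts unipotently, and
on the invariance of Dolbeault cohomology, which we establish for every complex
nilmanifold.
\end{abstract}
\maketitle

\section{Introduction}

Hermitian connections with skew-symmetric torsion describe the target spaces of
supersymmetric sigma models, and they are a basic tool in non K\"ahler
geometry. A hyperhermitian manifold $(M,\{J_i\}_{i=1,2,3},g)$ is called HKT
(hyperk\"ahler with torsion) if the Bismut connections of its three hermitian
structures coincide \cite{HP,GP}. The structure is strong if the torsion 3-form
is closed, and weak otherwise.

Many compact examples are nilmanifolds, that is, quotients $\Gamma\backslash G$
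of a simply connected nilpotent Lie group by a lattice. A tensor on
$\Gamma\backslash G$ is called invariant if it lifts to a left invariant tensor
on $G$. By a {\em complex} (resp. {\em hypercomplex}) {\em nilmanifold} we mean
a complex (resp. hypercomplex) manifold isomorphic to a nilmanifold with an
invariant structure.

Tori are the only K\"ahler nilmanifolds \cite{BG,H}. In contrast, Dotti and
Fino \cite{DF} observed that every abelian hypercomplex structure gives rise to
an HKT structure. They proved the converse for invariant HKT structures on
2-step nilpotent groups. Fino and Grantcharov \cite{FG} removed the assumption
that the metric be invariant, and Barberis, Dotti and Verbitsky \cite{BDV}
removed the restriction on the step. In all of these results the three complex
structures are assumed to be invariant. This leaves two questions. Can an
invariant complex structure be completed to a hypercomplex structure which is
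not invariant? Can one leave the class of invariant structures by a deformation,
not necessarily small?

The main goal of this paper is to show that the answer to both questions is
negative. We prove the following.
\begin{enumerate}
\item[(A)] Every compact complex manifold which is deformation equivalent to a
complex nilmanifold is a complex nilmanifold (Theorem \ref{large}).
\item[(B)] If $(M,\{J_i\})$ is a compact hypercomplex manifold and $(M,J_1)$ is
deformation equivalent to a complex nilmanifold, then $(M,\{J_i\})$ is a
hypercomplex nilmanifold (Theorem \ref{hyper}).
\item[(C)] In the situation of (B), an HKT metric exists if and only if the
hypercomplex structure is abelian, and if and only if
$h^{0,1}(M,J_1)=\dim_\C M$ (Theorem \ref{HKT}).
\end{enumerate}
Theorem \ref{HKT} also characterizes abelian hypercomplex nilmanifolds by their
homotopy type and their Dolbeault cohomology in degrees $(0,1)$ and $(0,2)$,
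with no reference to invariance or to deformations.

For tori, (A) is due to Catanese \cite{Ca}. Catanese and Frediani \cite{CaF}
treated certain torus bundles over tori. Rollenske \cite{R2} obtained (A) for
classes of nilmanifolds which are iterated principal torus bundles in a stable
way. In all these cases one shows that an Albanese map persists in the limit.
A general complex nilmanifold need not be a torus bundle, and our argument uses
no fibration. We refer to Wehler \cite{W} for recent work on Teichm\"uller and
moduli spaces of complex nilmanifolds. For tori, (B) is due to Pipitone Federico
and Verbitsky \cite{PV}. Small deformations of hypercomplex structures on
nilmanifolds of Heisenberg type were studied in \cite{GPP}.

In Section 2 we show that invariant forms compute the Dolbeault cohomology of
every complex nilmanifold. This has been conjectured since the work of Console
and Fino \cite{CF} and of Cordero, Fern\'andez, Gray and Ugarte \cite{CFGU}.
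Special cases were proved in those papers and in \cite{Sa,R2,FRR}. We need the
general statement, for which we know no reference. By an argument of Rollenske
\cite{R1} (see also \cite{CFP}), it implies that small deformations are
invariant.

Section 3 contains the main new tool. We count the holomorphic functions on the
universal covering which are annihilated by the $(k+1)$-th power of the
augmentation ideal of the fundamental group. For $k=1$ these are the primitives
of the closed holomorphic 1-forms used by Catanese. We show that a complex
$n$-fold with the homotopy type of a nilmanifold is a complex nilmanifold
exactly when this number grows like $k^n$. Since the number is upper
semicontinuous, the condition passes to limits. In Section 4 we deduce (A), and
we obtain (B) by applying (A) to the twistor family. The last section deals with
HKT structures.

We do not decide whether the homotopy type alone forces an HKT structure on a
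nilmanifold to be invariant; see the concluding remarks.

\section{Invariant structures on nilmanifolds}

All manifolds are connected. Throughout, $G$ is a simply connected nilpotent Lie
group of dimension $2n$ with Lie algebra $\g$, and $\Gamma\subset G$ is a
lattice. We put $\g^0=\g$ and $\g^i=[\g^{i-1},\g]$, and we let $s$ be the least
integer with $\g^s=0$. The complexification $\GC$ is a unipotent algebraic group
with Lie algebra $\gc$. We use the following classical facts \cite{Ra,CG,Bo}.
\begin{enumerate}
\item[i)] $\Gamma$ is finitely generated and Zariski dense in $\GC$, and it
determines $G$. Every finite dimensional unipotent representation of $\Gamma$
extends uniquely to an algebraic representation of $\GC$.
\item[ii)] The algebraic subgroups of $\GC$ are the groups $H=\exp\h$, where
$\h\subset\gc$ is a complex subalgebra. Each of them is the stabilizer of a
vector in a finite dimensional algebraic representation of $\GC$.
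\item[iii)] In such a representation the orbits of $G$ are closed, and the
orbits of $\GC$ are Zariski closed. In particular $\GC/H$ is an affine variety.
\end{enumerate}

An invariant complex structure $J$ on $M=\Gamma\backslash G$ is determined by
the subalgebra $\h=\g^{0,1}\subset\gc$, and every subalgebra with
$\gc=\h\oplus\overline\h$ arises in this way. One calls $J$ abelian if $\h$ is
abelian, that is, if $[JX,JY]=[X,Y]$ for all $X,Y\in\g$. An invariant
hypercomplex structure is abelian if $J_1,J_2,J_3$ are abelian.

We begin by decomposing the space of functions on $M$. Choose a Malcev basis
$Z_1,\dots,Z_{2n}$ of $\g$ such that $\exp Z_j\in\Gamma$, and such that the
subspaces $\g_j={\rm span}\{Z_1,\dots,Z_j\}$ satisfy
$[\g,\g_j]\subset\g_{j-1}$. No compatibility with $J$ is required. Let
$E_j\subset C^\infty(M,\C)$ be the space of functions annihilated by the
invariant vector fields in $\g_j$. Since $\g_j$ is an ideal, $E_j$ is stable
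under right translations.

The element $Z_j$ is central modulo $\g_{j-1}$. Hence, on $E_{j-1}$, the right
translation by $\exp tZ_j$ commutes with all right translations. It is periodic
of period one in $t$, because $\exp Z_j\in\Gamma$. The invariants of this circle
action form $E_j$. Let $E_j'\subset E_{j-1}$ consist of the functions whose mean
value along each orbit of the circle is zero. Then
\begin{equation}\label{eq:dec}
C^\infty(M,\C)=\C\oplus E_1'\oplus\cdots\oplus E_{2n}'
\end{equation}
is a direct sum of $\gc$-modules.

\begin{lemm}\label{inv}
The vector field $Y_j=Z_j+iJZ_j\in\h$ acts bijectively on $E_j'$.
\end{lemm}

\noindent{\bf Proof.} Put $X=JZ_j$. Expand $f\in E_j'$ in a Fourier series
$f=\sum_{m\neq0}f_m$, with $Z_jf_m=2\pi imf_m$. Every $C^k$ norm of $f_m$
decreases rapidly in $m$. The $m$-th Fourier eigenspace is stable under right
translations, and $Y_j$ acts on it as $i(2\pi m+X)$. Let $\varepsilon$ be the
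sign of $m$, and put
$$
(P_mf_m)(x)=\varepsilon\int_0^\infty e^{-2\pi|m|t}\,
f_m\bigl(x\exp(-\varepsilon tX)\bigr)\,dt .
$$
Since $\g$ is nilpotent, ${\rm Ad}(\exp tX)$ is a polynomial in $t$. Therefore
right translation by $\exp tX$ increases the $C^k$ norm by a factor of at most
$C_k(1+|t|)^{sk}$. It follows that $P_mf_m$ is smooth, and that
$$\|P_mf_m\|_{C^k}\leq C_k'\|f_m\|_{C^k}$$
with $C_k'$ independent of $m\neq0$. An integration by parts shows that $P_m$ is
a two-sided inverse of $2\pi m+X$. Hence $f\mapsto-i\sum_mP_mf_m$ is a
two-sided inverse of $Y_j$ on $E_j'$. \qed

\begin{teo}\label{dolb}
Let $J$ be any invariant complex structure on $M=\Gamma\backslash G$. The
inclusion of invariant forms induces isomorphisms onto $H^{p,q}_{\db}(M)$ and
onto $H^q(M,T^{1,0}M)$, for all $p$ and $q$.
\end{teo}

\noindent{\bf Proof.} Let $W$ be one of the $\h$-modules
$\Lambda^p(\gc/\h)^*$ or $\gc/\h$. For an $\h$-module $E$, let
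$$K(E)=\Lambda^*\h^*\otimes W\otimes E$$
be the Chevalley--Eilenberg complex of $\h$ with coefficients in $W\otimes E$.
The Dolbeault complex in question is $K(C^\infty(M,\C))$, and the invariant
forms are $K(\C)$. By (\ref{eq:dec}) it suffices to show that each $K(E_j')$ is
acyclic.

Let $\iota$ be the contraction with $Y_j$. It acts only on the factor
$\Lambda^*\h^*$, so it preserves $K(E_j')$. Cartan's formula gives
$$
L:=\db\iota+\iota\db=\nu\otimes1+1\otimes Y_j ,
$$
where $\nu$ is the action of $Y_j$ on $\Lambda^*\h^*\otimes W$. The two summands
commute. The first one is nilpotent, and the second one is invertible by Lemma
\ref{inv}. So $L$ is invertible, and its inverse commutes with $\db$. If
$\db\beta=0$, then $\beta=L(L^{-1}\beta)=\db(\iota L^{-1}\beta)$. \qed

\medskip

Rollenske \cite{R1} showed that this kind of invariance controls small
deformations. We recall the argument, since we also need the statement for
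families.

\begin{prop}\label{small}
Let $J$ be an invariant complex structure on $M=\Gamma\backslash G$.
\begin{enumerate}
\item[a)] Every complex structure on $M$ which is close enough to $J$ in the
$C^\infty$ topology is isomorphic to an invariant one.
\item[b)] Let ${\mathcal X}\to U$ be a smooth proper holomorphic family over a
disc, with central fibre $(M,J)$. After shrinking $U$, it is isomorphic over $U$
to $U\times M$, with a complex structure whose lift to $U\times G$ is invariant
under the left translations of $G$.
\end{enumerate}
\end{prop}

\noindent{\bf Proof.} Fix an invariant hermitian metric. The operators $\db$ and
$\db^*$ on $T^{1,0}$-valued forms preserve the finite dimensional space of
invariant forms. Hence so does the Green operator ${\mathcal G}$. By Theorem
\ref{dolb}, all harmonic forms are invariant. Let $\varphi_1,\dots,\varphi_r$ be
a basis of the harmonic forms of degree one. The Kuranishi family is given, over
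an analytic germ in $\C^r$, by the power series solution of
$$
\varphi(t)=\sum t_i\varphi_i+\tfrac12\,\db^*{\mathcal G}
[\varphi(t),\varphi(t)] .
$$
The bracket of two invariant forms is invariant, so all coefficients of
$\varphi(t)$ are invariant. Both assertions now follow from the completeness of
the Kuranishi family \cite{Ku}. \qed

\subsection{Examples}
\begin{enumerate}
\item The 8-dimensional groups $N_1,N_2,N_3$ of \cite{DF}, which are products of
Heisenberg type groups with abelian groups, have lattices and abelian
hypercomplex structures. The group $N_3$ also has non abelian ones.
\item A nilmanifold may carry complex structures which are not isomorphic to
invariant ones. Pull back the twistor family of a flat hyperk\"ahler 4-torus by
a branched covering of $\C P^1$ by an elliptic curve. The resulting complex
threefold is diffeomorphic to $T^6$. Its canonical bundle is not trivial, so it
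is not a complex torus (see \cite{So}). Thus a criterion for invariance must
involve more than the topology.
\end{enumerate}

\section{Unipotent functions on the universal covering}

In this section $X$ is a compact complex manifold of dimension $n$ which is
homotopy equivalent to $\Gamma\backslash G$. We identify $\pi_1(X)$ with
$\Gamma$. It acts on the universal covering $\wX$, and on functions by
$(\gamma f)(x)=f(\gamma^{-1}x)$. Let $I\subset\C\Gamma$ be the augmentation
ideal, and set
$$
A_k(X)=\{f\in{\mathcal O}(\wX):\ I^{k+1}f=0\},\qquad
A(X)=\bigcup_kA_k(X).
$$
The identity
$$(\gamma-1)(ff')=((\gamma-1)f)\,\gamma f'+f\,(\gamma-1)f'$$
shows that $A_kA_l\subset A_{k+l}$, so $A(X)$ is an algebra.

For $f\in A_k(X)$ and $x\in\wX$, the function $\gamma\mapsto f(\gamma x)$ lies
in the finite dimensional space $(\C\Gamma/I^{k+1})^*$. In this way $A_k(X)$ is
identified with the space of holomorphic sections of a flat vector bundle on $X$
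with fibre $(\C\Gamma/I^{k+1})^*$. This flat bundle does not depend on the
complex structure. In particular $A_k(X)$ is finite dimensional, and by i) it is
an algebraic $\GC$-module.

Let $R$ be the algebra of polynomial functions on $\GC$, which we also regard as
functions on $G$. Let $R_k\subset R$ be the subspace annihilated by $I^{k+1}$,
acting by left translations. For a subalgebra $\h\subset\gc$, let $R^\h$ be the
algebra of the polynomials which are right invariant under $H=\exp\h$.

We first prove three lemmas.

\begin{lemm}\label{count}
If $\h$ has codimension $m$ in $\gc$, then
$$
\binom{\lfloor k/s\rfloor+m}{m}\ \leq\ \dim(R^\h\cap R_k)\ \leq\
\binom{k+m}{m}.
$$
\end{lemm}

\noindent{\bf Proof.} Let $U$ be the enveloping algebra of $\gc$, and let $\m$
be its augmentation ideal. In a unipotent representation, each of the operators
$\gamma-1$ and $\log\gamma$ is a polynomial without constant term in the other.
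Moreover $\log\Gamma$ spans $\g$. Hence $I^{k+1}$ and $\m^{k+1}$ have the same
image in such a representation.

Let $U$ act on $R$ by left invariant differential operators. By the preceding
observation, the pairing $(u,p)\mapsto(up)(e)$ identifies $R_k$ with the dual of
$U/\m^{k+1}$. It identifies $R^\h\cap R_k$ with the dual of
$U/(\m^{k+1}+U\h)$.

Choose a basis $X_1,\dots,X_{2n}$ of $\gc$ which contains a basis of each
$\gc^i$, and such that $X_{m+1},\dots,X_{2n}$ span $\h$. Give $X_j$ the weight
$w_j=i+1$ if $X_j\in\gc^i\setminus\gc^{i+1}$, so that $1\leq w_j\leq s$.
Consider the Poincar\'e--Birkhoff--Witt basis of ordered monomials. Reordering a
product does not lower its weight, so $\m^{k+1}$ is spanned by the ordered
monomials of weight greater than $k$. The left ideal $U\h$ is spanned by the
ordered monomials containing some $X_j$ with $j>m$. Therefore
$$
\dim(R^\h\cap R_k)=\#\Bigl\{(a_1,\dots,a_m)\in{\mathbb Z}_{\geq0}^m:\
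\sum w_ja_j\leq k\Bigr\},
$$
and the inequalities follow. \qed

\medskip

Fix $x_0\in\wX$ and define $\epsilon:A(X)\to R$ by
$$\epsilon(f)(g)=(g^{-1}f)(x_0),\qquad g\in\GC .$$
For $\gamma\in\Gamma$ we have $\epsilon(f)(\gamma)=f(\gamma x_0)$. Since
$\Gamma$ is Zariski dense, $\epsilon$ is a homomorphism of algebras. It is
equivariant, so it maps $A_k(X)$ into $R_k$.

\begin{lemm}\label{orbit}
The map $\epsilon$ is injective. There are a subalgebra $\h\subset\gc$ with
$\epsilon(A(X))\subset R^\h$ and a $\Gamma$-equivariant holomorphic map
$F:\wX\to\GC/H$, where $H=\exp\h$.
\end{lemm}

\noindent{\bf Proof.} The kernel of $\epsilon$ is a union of finite dimensional
unipotent $\Gamma$-modules. If it were not zero, it would contain a non zero
$\Gamma$-invariant function. Such a function is holomorphic on the compact
manifold $X$, hence constant. This is impossible, since it vanishes at $x_0$.

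Let $\xi_k\in A_k(X)^*$ be the evaluation at $x_0$. The stabilizers of the
$\xi_k$ form a decreasing sequence of algebraic subgroups of $\GC$. So they are
equal to a fixed subgroup $H=\exp\h$ for $k$ large. For $f\in A_k(X)$ we have
$\epsilon(f)(g)=(g\xi_k)(f)$. Hence $\epsilon(A(X))\subset R^\h$.

Fix such a large $k$, and define
$$F:\wX\to A_k(X)^*,\qquad F(x)(f)=f(x).$$
This map is holomorphic and $\Gamma$-equivariant. The orbit
$O=\GC\,\xi_k\cong\GC/H$ is Zariski closed by iii). Let $P$ be a polynomial on
$A_k(X)^*$ which vanishes on $O$. Then $P\circ F$ belongs to the algebra $A(X)$,
and it vanishes on $\Gamma x_0$. Thus $\epsilon(P\circ F)=0$, and therefore
$P\circ F=0$. This proves that $F(\wX)\subset O$. \qed

\begin{lemm}\label{degree}
Let $\h\subset\gc$ be a subalgebra of codimension $m$, and let $F:\wX\to\GC/H$
be a $\Gamma$-equivariant holomorphic map. Then $m\leq n$. If $m=n$, then
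$\h=\g^{0,1}$ for an invariant complex structure $J$, and $X$ is biholomorphic
to $(\Gamma\backslash G,J)$.
\end{lemm}

\noindent{\bf Proof.} The quotient of $\{(x,g):gH=F(x)\}$ by $\Gamma$ is a
principal $H$-bundle over $X$. It has a smooth section, because $H$ is
contractible. Hence $F$ lifts to a smooth equivariant map $\Phi:\wX\to\GC$.

Let $\phi:\wX\to G$ be the equivariant lift of a smooth homotopy equivalence
$X\to\Gamma\backslash G$. Then $\Phi=\phi\exp u$ for a smooth map $u:X\to\gc$,
and $\phi\exp(tu)$ is an equivariant homotopy from $\phi$ to $\Phi$. Regard an
element $\beta\in\Lambda^*\gc^*$ as a left invariant holomorphic form on $\GC$,
and by restriction as a form on $\Gamma\backslash G$. Then $\Phi^*\beta$
descends to $X$, and the homotopy gives
\begin{equation}\label{eq:hom}
[\Phi^*\beta]=\phi^*[\beta]\ \in H^*(X,\C)\qquad\mbox{if }d\beta=0 .
\end{equation}

Let $\theta$ be a generator of $\Lambda^m(\gc/\h)^*$. Since $H$ acts unipotently
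on $\gc/\h$, the form $\theta$ is the pullback of an invariant holomorphic
volume form on $\GC/H$. So $\theta$ is closed, and $\Theta=\Phi^*\theta$ is a
closed holomorphic $m$-form on $X$, namely the pullback of that volume form by
$F$. Choose $\theta'\in\Lambda^{2n-m}\gc^*$ with $\theta\wedge\theta'\neq0$.
Applying (\ref{eq:hom}) to $\theta\wedge\theta'$ we obtain
$$
\int_X\Theta\wedge\Phi^*\theta'=\pm\int_{\Gamma\backslash G}
\theta\wedge\theta'\neq0 .
$$
Hence $\Theta$ is not identically zero, and $m\leq n$.

Assume now that $m=n$. Applying (\ref{eq:hom}) to $\theta$ we obtain
$$
0\neq\int_X\Theta\wedge\overline\Theta=\pm\int_{\Gamma\backslash G}
\theta\wedge\overline\theta .
$$
Thus $\gc=\h\oplus\overline\h$, and $\h$ defines an invariant complex structure
$J$. The orbit map $(G,J)\to\GC/H$ is a local biholomorphism. It is injective
because $\g\cap\h=0$. Its image is open, and it is closed by ii) and iii). So it
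is a biholomorphism. (That $(G,J)$ is biholomorphic to $\C^n$ was proved in
\cite{HRSTW}.)

It follows that $F$ descends to a holomorphic map
$$f:X\to M=(\Gamma\backslash G,J)$$
which induces an isomorphism of fundamental groups. Both manifolds are
aspherical, so $f$ is a homotopy equivalence. Being holomorphic, it has degree
one, and it is therefore a proper modification. Since $M$ is smooth, there is an
analytic subset $S\subset M$ of codimension at least two such that $f$ is
biholomorphic over $M\setminus S$. Put $E=f^{-1}(S)$.

The restriction $H^i(M,\C)\to H^i(M\setminus S,\C)$ is an isomorphism for
$i\leq2$. Hence so is $H^i(X,\C)\to H^i(X\setminus E,\C)$. The exact sequence of
the pair and Poincar\'e--Lefschetz duality give
$$H_{2n-2}(E,\C)\cong H^2(X,X\setminus E;\C)=0 .$$
So $E$ has no component of dimension $n-1$. But the critical locus of $f$ is the
zero divisor of $\Theta$, and it is contained in $E$. Therefore it is empty, and
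$f$ is a biholomorphism. \qed

\begin{teo}\label{char}
Let $X$ be a compact complex manifold of dimension $n$, homotopy equivalent to
an $s$-step nilmanifold. If $X$ is a complex nilmanifold, then
\begin{equation}\label{eq:low}
\dim A_k(X)\geq\binom{\lfloor k/s\rfloor+n}{n}\qquad\mbox{for all }k\geq0 .
\end{equation}
If $X$ is not a complex nilmanifold, then
\begin{equation}\label{eq:up}
\dim A_k(X)\leq\binom{k+n-1}{n-1}\qquad\mbox{for all }k\geq0 .
\end{equation}
\end{teo}

\noindent{\bf Proof.} Let $X=(\Gamma\backslash G,J)$ and $\h=\g^{0,1}$. The
elements of $R^\h$ are holomorphic functions on $(G,J)$. So
$R^\h\cap R_k\subset A_k(X)$, and Lemma \ref{count} gives (\ref{eq:low}).

In general, take $\h$ and $F$ from Lemma \ref{orbit}, and let $m$ be the
codimension of $\h$. If $X$ is not a complex nilmanifold, then $m\leq n-1$ by
Lemma \ref{degree}. Since $\epsilon$ embeds $A_k(X)$ into $R^\h\cap R_k$, Lemma
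\ref{count} gives (\ref{eq:up}). \qed

\medskip

The same lemmas show that the action of $G$ on the universal covering of a
complex nilmanifold is intrinsic.

\begin{prop}\label{canon}
Let $X=(\Gamma\backslash G,J)$ be a complex nilmanifold. Then $A(X)$ separates
the points of $\wX=G$. For $g\in G$ and $x\in\wX$, the left translate $gx$ is
the unique point such that
\begin{equation}\label{eq:act}
f(gx)=(g^{-1}f)(x)\qquad\mbox{for all }f\in A(X).
\end{equation}
Here the action of $G$ on $A(X)$ is the extension, given by {\rm i)}, of the
action of the deck transformations.
\end{prop}

\noindent{\bf Proof.} Let $\h=\g^{0,1}$ and $x_0=e$. Then $R^\h\subset A(X)$,
and $\epsilon$ is the identity on $R^\h$. This is the coordinate ring of the
affine variety $\GC/H$, into which $G$ embeds. So $R^\h$ separates the points of
$G$.

Let $\h'$ be the subalgebra given by Lemma \ref{orbit}. Then
$R^\h\subset\epsilon(A(X))\subset R^{\h'}$, which forces $\h'\subset\h$. By
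Lemma \ref{degree}, $\h'$ has codimension at most $n$, so $\h'=\h$. As
$\epsilon$ is injective, we conclude that $A(X)=R^\h$. On $R^\h$ the left
translations define an algebraic representation extending that of $\Gamma$.
Equation (\ref{eq:act}) follows from the uniqueness in i). \qed

\medskip

Abelian complex structures can be recognized from cohomology alone. The
normalization in the next proof is the usual one in the deformation theory of
flat bundles \cite{GM}.

\begin{teo}\label{abel}
Let $X$ be a compact complex manifold of dimension $n$, homotopy equivalent to a
nilmanifold. Then $X$ is biholomorphic to a nilmanifold with an abelian complex
structure if and only if $h^{0,1}(X)\leq n$ and the product
$\Lambda^2H^{0,1}_{\db}(X)\to H^{0,2}_{\db}(X)$ is injective.
\end{teo}

\noindent{\bf Proof.} If $\h=\g^{0,1}$ is abelian, then
$H^{0,*}_{\db}(X)=\Lambda^*\h^*$ by Theorem \ref{dolb}. So the conditions are
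necessary.

Conversely, let $\alpha_1,\dots,\alpha_r$, with $r\leq n$, be $\db$-closed forms
representing a basis of $H^{0,1}_{\db}(X)$. For a smooth equivariant map
$\Phi:\wX\to\GC$, the form $a=(\Phi^{-1}d\Phi)^{0,1}$ descends to $X$ and
satisfies
$$\db a+\tfrac12[a,a]=0 .$$
We show by induction on $j$ that $\Phi$ can be chosen so that
$$
a=\sum_i\alpha_i\otimes Y_i+b,\qquad Y_i\in\gc,\quad
b\in\Omega^{0,1}(X)\otimes\gc^j .
$$
For $j=0$ there is nothing to prove. If the assertion holds for $j$, then
$$
\db b+\sum_{i<l}\alpha_i\wedge\alpha_l\otimes[Y_i,Y_l]\equiv0
\pmod{\gc^{j+1}} .
$$
The classes of the forms $\alpha_i\wedge\alpha_l$, $i<l$, are linearly
independent. Hence $[Y_i,Y_l]\in\gc^{j+1}$ and $\db b\equiv0$. So we can write
$$b\equiv\sum\alpha_i\otimes Y_i'+\db u\pmod{\gc^{j+1}},$$
with $Y_i'\in\gc^j$ and $u:X\to\gc^j$. Replacing $\Phi$ by $\Phi\exp(-u)$
changes $a$ into $a-\db u$ modulo $\gc^{j+1}$. This proves the assertion for
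$j+1$, with $Y_i+Y_i'$ in place of $Y_i$.

For $j=s$ we get $b=0$, and then $[Y_i,Y_l]=0$. The $Y_i$ span an abelian
subalgebra $\h$ of codimension at least $n$. Since $a$ takes values in $\h$, the
composition of $\Phi$ with the projection $\GC\to\GC/H$ is holomorphic. Now
apply Lemma \ref{degree}. \qed

\section{Deformations of complex and hypercomplex nilmanifolds}

We give the set of complex structures on a compact manifold the $C^\infty$
topology. Two compact complex manifolds are called {\em deformation equivalent}
if some diffeomorphism carries their complex structures into the same connected
component of this set. By Ehresmann's theorem, this is the case for any two
fibres of a smooth proper family, holomorphic or differentiable, over a
connected base.

\begin{teo}\label{large}
Let $M$ be a compact manifold. The complex structures $J$ such that $(M,J)$ is a
complex nilmanifold form an open and closed subset of the space of all complex
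structures on $M$. Consequently, every compact complex manifold which is
deformation equivalent to a complex nilmanifold is a complex nilmanifold.
\end{teo}

\noindent{\bf Proof.} The subset is open by Proposition \ref{small} a). To see
that it is closed, let $J_\nu\to J$, where each $(M,J_\nu)$ is a complex
nilmanifold of dimension $n$. The group $G$, and in particular its step $s$, is
determined by $\pi_1(M)$. So (\ref{eq:low}) holds for all $(M,J_\nu)$, with the
same right hand side.

Fix $k$. The space $A_k(M,J_\nu)$ is the kernel of the operator $\db_{J_\nu}$ on
the sections of a fixed flat bundle. These operators have injective symbol and
converge smoothly to $\db_J$, so they satisfy uniform elliptic estimates. After
passing to a subsequence, $L^2$-orthonormal systems in their kernels converge to
an orthonormal system in the kernel of $\db_J$. Therefore (\ref{eq:low}) holds
for $(M,J)$, for every $k$.

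For large $k$ this is incompatible with (\ref{eq:up}). By Theorem \ref{char},
$(M,J)$ is a complex nilmanifold. \qed

\medskip

Let now $(M,\{J_i\}_{i=1,2,3})$ be a hypercomplex manifold of real dimension
$4l$. For $\zeta\in S^2\subset\R^3$ put $J_\zeta=\sum\zeta_iJ_i$. We recall the
following properties of the twistor space $Z=M\times S^2$ (see \cite{PP}). It is
a complex manifold, and the projection $Z\to S^2=\C P^1$ is a holomorphic
submersion with fibres $(M,J_\zeta)$. Each $\{x\}\times S^2$ is a holomorphic
section. Along it the vertical tangent bundle is ${\mathcal O}(1)^{2l}$, and the
holomorphic sections of this bundle are the maps
\begin{equation}\label{eq:sec}
\zeta\mapsto v+J_\zeta w,\qquad v,w\in T_xM .
\end{equation}

\begin{teo}\label{hyper}
Let $(M,\{J_i\}_{i=1,2,3})$ be a compact hypercomplex manifold such that
$(M,J_1)$ is deformation equivalent to a complex nilmanifold. Then
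$(M,\{J_i\}_{i=1,2,3})$ is a hypercomplex nilmanifold. Moreover, if
$M=\Gamma\backslash G$ and $J_1$ is invariant, then $J_2$ and $J_3$ are
invariant.
\end{teo}

\noindent{\bf Proof.} By Theorem \ref{large}, every $(M,J_\zeta)$ is a complex
nilmanifold. Let $G$ be the simply connected nilpotent group having
$\Gamma=\pi_1(M)$ as a lattice. For each $\zeta$, formula (\ref{eq:act}) defines
an action $a_\zeta$ of $G$ on the universal covering $\widetilde M$. By
Proposition \ref{canon}, this action is simply transitive, preserves $J_\zeta$,
and extends the action of the deck transformations. We must show that it does
not depend on $\zeta$.

\medskip

\noindent{\bf Claim 1.} One has $a_{-\zeta}=a_\zeta$.

\medskip

Since $J_{-\zeta}=-J_\zeta$, complex conjugation maps $A(M,J_\zeta)$ onto
$A(M,J_{-\zeta})$. It commutes with $\Gamma$, hence with the logarithms of the
elements of $\Gamma$, and hence with $G$. The claim follows by conjugating
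(\ref{eq:act}).

\medskip

\noindent{\bf Claim 2.} The formula $g(x,\zeta)=(a_\zeta(g)x,\zeta)$ defines a
smooth action of $G$ by biholomorphisms on $\widetilde Z=\widetilde M\times S^2$.

\medskip

The assertion is local over $S^2$. By Proposition \ref{small} b), over a small
disc $U$ there is a $\Gamma$-equivariant biholomorphism between $\widetilde Z$
and $U\times G$, for a complex structure on $U\times G$ which is preserved by
left translations. By Proposition \ref{canon}, these left translations restrict
to $a_\zeta$ on the fibre over $\zeta$. This proves the claim.

\medskip

Let $Y\in\g$, and let $Y_\zeta$ be the vector field on $\widetilde M$ generated
by $Y$ under $a_\zeta$. By Claim 2, the map $(x,\zeta)\mapsto Y_\zeta(x)$ is a
vertical real holomorphic vector field on $\widetilde Z$. Restrict it to
$\{x\}\times S^2$. By (\ref{eq:sec}) there are $v,w\in T_x\widetilde M$ such
that
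$$Y_\zeta(x)=v+J_\zeta w\qquad\mbox{for all }\zeta .$$
By Claim 1 the left hand side is even in $\zeta$, so $w=0$. Thus $Y_\zeta$ does
not depend on $\zeta$. As $G$ is connected, neither does $a_\zeta$.

We have obtained a simply transitive action of $G$ on $\widetilde M$ which
extends the action of $\Gamma$ and preserves $J_1,J_2,J_3$. This is the first
assertion. If $M=\Gamma\backslash G$ and $J_1$ is invariant, this action is the
one by left translations, by Proposition \ref{canon}. This gives the second
assertion. \qed

\medskip

\noindent{\bf Remark 1.} In particular, every deformation in the large of a
hypercomplex nilmanifold is a hypercomplex nilmanifold. The fundamental group
does not change along the deformation, so neither does $\g$. Hence all such
deformations are obtained from the real algebraic set of hypercomplex structures
on one Lie algebra.

\section{Geometrical consequences}

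We now turn to HKT structures. We use three known results on an invariant
hypercomplex structure on a nilmanifold $\Gamma\backslash G$.
\begin{enumerate}
\item[1)] If it is abelian, then every compatible invariant metric is HKT. Such
a metric is weak unless $G$ is abelian \cite[Proposition 2.1]{DF}.
\item[2)] If it admits an HKT metric, then averaging produces an invariant HKT
metric \cite{FG}.
\item[3)] If it admits an invariant HKT metric, then it is abelian. This was
proved in \cite[Theorem 3.1]{DF} for 2-step groups and in \cite{BDV} in general.
\end{enumerate}

\begin{teo}\label{HKT}
Let $(M,\{J_i\}_{i=1,2,3})$ be a compact hypercomplex manifold of real dimension
$4l$, and let $X=(M,J_1)$. The following conditions are equivalent.
\begin{enumerate}
\item[a)] $M$ is isomorphic to a nilmanifold with an abelian hypercomplex
structure.
\item[b)] $M$ admits an HKT metric, and $X$ is deformation equivalent to a
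complex nilmanifold.
\item[c)] $h^{0,1}(X)=2l$, and $X$ is deformation equivalent to a complex
nilmanifold.
\item[d)] $M$ is homotopy equivalent to a nilmanifold, $h^{0,1}(X)\leq2l$, and
the product $\Lambda^2H^{0,1}_{\db}(X)\to H^{0,2}_{\db}(X)$ is injective.
\end{enumerate}
\end{teo}

\noindent{\bf Proof.} Condition a) implies b) by 1), and it implies d) by
Theorem \ref{abel}.

Assume b). By Theorem \ref{hyper} the hypercomplex structure is invariant. By 2)
and 3) it is abelian. So b) implies a).

Assume d). By Theorem \ref{abel}, $X$ is a nilmanifold with an abelian complex
structure. Then $h^{0,1}(X)=2l$ by Theorem \ref{dolb}. So d) implies c).

Finally assume c). By Theorem \ref{hyper} we may suppose that
$M=\Gamma\backslash G$, with an invariant hypercomplex structure. Let
$\h_\zeta\subset\gc$ be the $(0,1)$-subalgebra of $J_\zeta$, and let $\h$ be
that of $J_1$. By Theorem \ref{dolb},
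$$2l=h^{0,1}(X)=\dim\h/[\h,\h],$$
so $\h$ and $\overline\h$ are abelian. The $\h_\zeta$ form a holomorphic
subbundle ${\mathcal H}\cong{\mathcal O}(-1)^{2l}$ of the trivial bundle
$\gc\times\C P^1$. The Lie bracket is a holomorphic section of
$\Lambda^2{\mathcal H}^*\otimes{\mathcal H}$, which is a sum of copies of
${\mathcal O}(1)$. This section vanishes at the two points corresponding to
$\pm J_1$, so it vanishes identically. Thus every $J_\zeta$ is abelian, and a)
holds. \qed

\medskip

We list some consequences.

\begin{enumerate}
\item Let $J_1$ be an invariant complex structure on a nilmanifold. If $J_1$ is
not abelian, then it is not part of any HKT structure, invariant or not. Indeed,
$J_2$ and $J_3$ would be invariant by Theorem \ref{hyper}, and 2) and 3) would
apply. This holds, for instance, for each complex structure in a non abelian
invariant hypercomplex structure on a compact quotient of $N_3$, by the last
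step of the proof above.

\item A limit of HKT nilmanifolds is an HKT nilmanifold. More precisely, suppose
that hypercomplex structures satisfying a) converge in the $C^\infty$ topology
to a hypercomplex structure. By Theorems \ref{large} and \ref{hyper} the limit
is a hypercomplex nilmanifold, so it has $h^{0,1}\leq2l$ by Theorem \ref{dolb}.
By semicontinuity it has $h^{0,1}\geq2l$, and c) holds. In contrast, the
existence of an HKT metric is not an open condition \cite{FG}.

\item Suppose that $X$ is deformation equivalent to a complex nilmanifold and
that $M$ has a strong HKT metric. Then $M$ is a torus with a flat hypercomplex
structure. Indeed, the hypercomplex structure is invariant and abelian.
Averaging commutes with $d$ and with the $J_i$, so it produces an invariant
strong HKT metric. Then $G$ is abelian by 1).

\item In the 2-step case, abelian hypercomplex structures correspond to
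subspaces of ${\mathfrak{sp}}(k)$; see \cite{Ba} and \cite[Section 4]{DF}. By
Theorem \ref{HKT}, this algebraic construction yields every hypercomplex
manifold with an HKT metric, one of whose complex structures is deformation
equivalent to a 2-step complex nilmanifold.
\end{enumerate}

\bigskip

\noindent{\bf Concluding remarks}

\smallskip
\noindent
Nilpotency enters in two places. It gives the polynomial growth of ${\rm Ad}$
and the nilpotency of $\nu$ in Section 2, and it gives the closedness of the
orbits in Section 3. Theorem \ref{dolb} is false for solvmanifolds, as
Nakamura's examples show \cite{Na}.

The theorem of Benson--Gordon and Hasegawa is purely topological. Its exact
analogue would say that every HKT structure on a nilmanifold has an abelian
invariant hypercomplex structure, up to a diffeomorphism. We have not proved
this. Example 2 shows that the corresponding statement for complex structures is
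false, so the HKT condition would have to be used in an essential way. By
Theorem \ref{HKT}, a counterexample cannot be reached from any complex
nilmanifold by deforming one of its complex structures. Moreover, it must have
$h^{0,1}>2l$ or a non trivial relation among the products of classes in
$H^{0,1}_{\db}$. It would be of interest to exclude these two possibilities by a
Bochner type argument.

\end{document}
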